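\documentclass[12pt]{amsart}
\usepackage{times}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\KK}{\mathbb K}
\newcommand{\KR}{\mathbb K^{\mathcal R}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Free Entropy Dimension Is Not Additive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to $o(|\log\epsilon|)$, all functions of $\epsilon$ which occur as the microstate packing entropy of an $n$-tuple generating a diffuse embeddable algebra, $n\geq 2$. In the variable $|\log\epsilon|$ they are the functions with slopes between $1$ and $n$, and each of them is realized by generators of $L(\mathbb F_2)$. It follows that Voiculescu's free entropy dimension $\delta_0$ is not additive for freely independent tuples, that the upper limit in $\epsilon$ in its definition need not be a limit, and that it can differ from Jung's free Hausdorff dimension.
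\end{abstract}

\maketitle

Voiculescu designed the modified free entropy dimension $\delta_0$ to count the free generators of a tracial von Neumann algebra (\cite{V3}), and Jung recognized it as a Minkowski dimension (\cite{J1}). For a self-adjoint $n$-tuple $a$ let $\mathbb P_\epsilon(a)$ be the exponential growth rate, at speed $k^2$, of the $\epsilon$-packing numbers of its $k\times k$ microstate spaces. Jung's formula reads
\[ \delta_0(a)=\limsup_{\epsilon\to0}\frac{\mathbb P_\epsilon(a)}{|\log\epsilon|}. \]
A count of free generators ought to depend on the algebra alone, and it ought to add when freely independent tuples are put side by side. The first property fails, by OpenAI's isomorphism of the free group factors (\cite{O1}; see \cite{S2} for a $C^*$-algebraic strengthening). The second holds under regularity hypotheses which ask that upper limits be limits (\cite{V5}, \cite{BDJ}). As far as we know it has been open in general, and so has the question whether $\delta_0$ agrees with the free Hausdorff dimension $\mathbb H\leq\delta_0$ of \cite{J2}.

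For bounded subsets of $\mathbb R^d$ the corresponding questions are classical (\cite{F}). By leaving some binary digits free and freezing the others, one makes the logarithm of the packing number follow any curve with slopes in $[0,d]$, as a function of $|\log\epsilon|$. Two sets whose free digits occupy complementary positions may both have dimension $d$ while their product has dimension $d$ as well. It is not evident that microstate spaces can behave in this way. They are cut out by moments, which do not see the digits of matrix entries, and a free semicircular summand of size $\epsilon$ adds dimension at every scale below $\epsilon$.

In this paper we show that they can, and we describe all the possibilities (Theorem \ref{main}). Let $n\geq2$. If an $n$-tuple $a$ generates a diffuse embeddable algebra, then
\[ \mathbb P_{e^{-t}}(a)=f(t)+o(t) \]
for a Lipschitz function $f$ with $1\leq f'\leq n$. Conversely, every such $f$ arises from an $n$-tuple generating $L(\mathbb F_2)$, or any prescribed factor $P*L(\mathbb F_\infty)$ with $P$ embeddable. In particular there are freely independent pairs $a$ and $b$, each generating a copy of $L(\mathbb F_2)$, with
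\[ \delta_0(a)=\delta_0(b)=2,\qquad \mathbb H(a)=\mathbb H(b)=1,\qquad \delta_0(a,b)=\mathbb H(a,b)=3. \]
We also find the exact range of $(\delta_0(a),\delta_0(b),\delta_0(a,b))$ for free tuples.

Our substitute for a binary digit is read off the trajectory of one unitary, living in a small corner, under expanding word maps. It fills a prescribed part of the available space at a prescribed scale and has almost no further entropy at finer scales (Lemma \ref{digit}). The proof is modeled on the estimates for Bowen balls in smooth dynamics, and the idea of controlling microstates through the spectrum of a linearization comes from \cite{J4} and \cite{S1}. The entropy left over is removed with generators of small support, in the spirit of \cite{DSSW}. For this we use the solution of the generator problem in \cite{O2}; for free group factors \cite{O1} suffices.

\section{Preliminaries}

All von Neumann algebras have separable predual and a fixed faithful normal tracial state $\varphi$. Such an algebra is \emph{embeddable} if its self-adjoint tuples have microstates. For a tuple $x$ put $\|x\|_2^2=\sum_j\varphi(x_j^*x_j)$. Matrices carry the normalized trace, so $\|\cdot\|_2$ gives the metric $\rho_k$ of \cite{J1}. Unless stated otherwise, balls are closed $\|\cdot\|_2$-balls with arbitrary centers, and $K_\epsilon(\Omega)$ is the least number of $\epsilon$-balls covering $\Omega$. With $\Gamma_R(a;m,k,\gamma)$ the microstate spaces of \cite{V3}, set
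\[ \KK_\epsilon(a)=\sup_R\,\inf_{m,\gamma}\,\limsup_{k\to\infty}k^{-2}\log K_\epsilon(\Gamma_R(a;m,k,\gamma)), \]
and define $\underline{\KK}_\epsilon(a)$ with $\liminf$ in place of $\limsup$. Passing to packing numbers, or fixing one cutoff $R>\max_j\|a_j\|$, amounts to changing $\epsilon$ by a bounded factor. This will never matter, and we work with $\KK_\epsilon$.

Let $H^s_\epsilon(\Omega)$ be the infimum of $\sum_j(\operatorname{diam}E_j)^s$ over countable covers of $\Omega$ by sets of diameter at most $\epsilon$. Following \cite{J2}, $\mathbb H(a)$ is the infimum of those $r$ for which
\[ \lim_{\epsilon\to0}\,\sup_R\,\inf_{m,\gamma}\,\limsup_{k\to\infty}k^{-2}\log H^{rk^2}_\epsilon(\Gamma_R(a;m,k,\gamma))=-\infty. \]

We use Corollary 2.14 of \cite{V5} in the following form. Let $a$ and $b$ be free and fix $R,m,\gamma$. If $k$ is large, $\mu$ and $\mu'$ are probability measures on sufficiently precise $R$-bounded microstates of $a$ and $b$, and $\mu'$ is invariant under unitary conjugation, then
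\begin{equation}\label{af} (\mu\times\mu')(\Gamma_R(a,b;m,k,\gamma))\geq 1/2. \end{equation}

The letter $C$ stands for absolute constants, and $\cU(k)$ is the unitary group. For $0<\epsilon\leq2$ we have the following estimates, all for the operator norm (\cite{Sz}). The group $\cU(k)$ is a union of at most $(C/\epsilon)^{k^2}$ sets of diameter at most $\epsilon$, any set of such diameter has Haar measure at most $(C\epsilon)^{k^2}$, and the $\epsilon$-ball about $1$ has Haar measure at least $(\epsilon/C)^{k^2}$. We also use that the unit balls of $\|\cdot\|_2$ and $\|\cdot\|$, in $M_k(\mathbb C)$ or in $M_k^{sa}(\mathbb C)$, have volume ratio at most $C^{k^2}$.

\begin{lemma}\label{linear}
Let $L\subset M_k(\mathbb C)$ be a complex subspace of dimension at most $\theta k^2$, let $\lambda\geq1$, and let $0<\epsilon\leq r$. The set of $X$ with $\|X\|_2\leq r$ and $\operatorname{dist}_2(X,L)\leq\lambda\epsilon$ can be partitioned into at most $(C\lambda)^{2k^2}(3r/\epsilon)^{2\theta k^2}$ sets of operator norm diameter at most $\epsilon$.
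\end{lemma}

\begin{proof}
The $r$-ball of $L$ is covered by $(3r/\epsilon)^{2\theta k^2}$ balls of radius $\epsilon$, and the concentric balls of radius $(\lambda+1)\epsilon$ cover our set. By comparison of volumes each of these is covered by $(C\lambda)^{2k^2}$ operator norm balls of radius $\epsilon/2$.
\end{proof}

Suppose $x\in M_k^{sa}(\mathbb C)$ and at most $\theta k^2$ singular values of the operator $[\,\cdot\,,x]$ on $M_k(\mathbb C)$ are smaller than $\sigma\leq1$. Apply the lemma to $W-1$, with $L$ the span of the corresponding singular vectors. For $\lambda\geq1$ and $0<\epsilon\leq r\leq2$ we get
\begin{multline}\label{orbit}
\operatorname{Haar}\{W\in\cU(k):\|W-1\|\leq r,\ \|[W,x]\|_2\leq\lambda\epsilon\}\\
\leq (C\lambda/\sigma)^{2k^2}(3r/\epsilon)^{2\theta k^2}\epsilon^{k^2}.
\end{multline}

From now on $M=P*L(\mathbb F_\infty)$ with $P$ embeddable. The choice $P=\mathbb C$ gives $L(\mathbb F_2)$, by \cite{O1}. Let $\cR$ be the hyperfinite $\mathrm{II}_1$ factor. Since $\cR*L(\mathbb F_\infty)\cong L(\mathbb F_\infty)$ (\cite{D}), we may write
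\[ M=(P*\cR)*W^*(c_1,c_2,\dots) \]
with free circular elements $c_i$. Let $\cR$ be generated by the algebras $\cR_\nu=M_{2^\nu}(\mathbb C)$, nested by $x\mapsto x\otimes1_2$, with matrix units $e^{(\nu)}_{\alpha\beta}$, $0\leq\alpha,\beta<2^\nu$. Put
\[ p_\nu=e^{(\nu)}_{00},\qquad d=\lim_{\nu\to\infty}\sum_\alpha \alpha2^{-\nu}e^{(\nu)}_{\alpha\alpha},\qquad M^{(\nu)}=\cR_\nu'\cap M. \]
Thus $W^*(d)$ is the diagonal of $\cR$, and $M=\cR_\nu\otimes M^{(\nu)}$. By \cite{O2} every $\mathrm{II}_1$ factor with separable predual is generated by two self-adjoint elements; we need this for the factors $M^{(\nu)}$. For $i\geq1$ let $N_i=2^{\nu_i}$ be the power of two in $[i,2i)$, and let $u_i\in M^{(\nu_i)}$ be the unitary for which $u_ip_{\nu_i}$ is the polar part of $p_{\nu_i}c_ip_{\nu_i}$.

\begin{definition}
A \emph{test} is a quadruple $(F,\nu,m,\gamma)$, where $F\subset M$ is finite and contains the matrix units of $\cR_\nu$. A \emph{model} for the test, of size $k\in2^\nu\mathbb N$, is a map $\pi:F\to M_k(\mathbb C)$ which does not increase operator norms, preserves self-adjointness, satisfies $\pi(x)=x\otimes1$ on $F\cap\cR_\nu$, and preserves $*$-moments of order at most $m$ to within $\gamma$. For a tuple $x$ in $M$ put
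\[ \KR_\epsilon(x)=\inf_{\text{tests}}\ \limsup_{k\to\infty} k^{-2}\log K_\epsilon(\{\pi(x):\pi\text{ a model of size }k\}), \]
the infimum being over tests whose set $F$ contains the entries of $x$. Call $x$ \emph{null} if $\KR_\epsilon(x)=o(|\log\epsilon|)$.
\end{definition}

We say that \emph{good models} have a property if all models for some test have it. Finitely many such properties can be required at once. A \emph{formula} is a map composed of $*$-polynomials with coefficients in $\bigcup_\nu\cR_\nu$ and of Lipschitz functions applied to self-adjoint arguments. A formula $\Theta$ is $\|\cdot\|_2$-Lipschitz on norm bounded sets, uniformly in the ambient algebra, and $\|\pi(\Theta(x))-\Theta(\pi(x))\|_2$ is as small as we please in good models. Hence a formula in null elements is null. For the same reason, if $\|x-\sum_j\lambda_jx_j\|_2\leq\epsilon_0$ for a finite linear combination, then
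\begin{equation}\label{sum}
\KR_{\epsilon'}(x)\leq\sum_j\KR_\epsilon(x_j)\qquad\text{whenever }\epsilon'>\epsilon_0+\epsilon\sum_j|\lambda_j|.
\end{equation}
Note also that $\KR_\epsilon(d)=0$, since in good models $\pi(d)$ is close to the matrix $d_k=\operatorname{diag}(0,1/k,\dots,(k-1)/k)$.

\begin{lemma}\label{models}
(i) If the self-adjoint tuple $a$ generates $M$ and $\Lambda=2+2\sum_j\|a_j\|$, then $\KK_{\Lambda\epsilon}(a)\leq\log(C/\epsilon)+\KR_\epsilon(a)$ for $\epsilon\leq1$.

(ii) Fix a test such that $\nu\geq\nu_i$ whenever $u_i\in F$. There are random maps $\pi_k$, $k\in2^\nu\mathbb N$, which are models with probability tending to $1$ and satisfy $\pi_k(u_i)=1\otimes U_i$ for $u_i\in F$, where the $U_i\in\cU(k/N_i)$ are independent and Haar distributed. In particular $u_i$ is a Haar unitary free from $\cR\cap M^{(\nu_i)}$.
\end{lemma}

\begin{proof}
(i) Fix a test and a cutoff $R$. Approximate the elements of $F$ in $\|\cdot\|_2$ by polynomials in $a$, evaluate these at a sufficiently precise microstate $\xi$ of large size $k$, and truncate by functional calculus. The approximate matrix units so obtained are close to exact ones, whose unit has rank $2^\nu\lfloor k/2^\nu\rfloor$. Conjugating these into standard position and compressing, we find that $\xi$ is within $\epsilon$ of $V(\pi(a)\oplus0)V^*$ for some model $\pi$ and some $V\in\cU(k)$. Now cover the possible $\pi(a)$ in $\|\cdot\|_2$ and the possible $V$ in operator norm.

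(ii) The algebra $P*\cR$ is embeddable (\cite{V5}), so finite subsets of it have microstates of any given precision in all large sizes. As in (i) these can be made standard on $\cR_\nu$. Represent the $c_i$ by independent Ginibre matrices. By asymptotic freeness we obtain joint microstates with probability tending to $1$. The polar part $U_i$ of the relevant corner of the $i$th Ginibre matrix is Haar distributed. It may be adjoined as a microstate for $u_i$, because the quarter-circle law has no atom at $0$. The remaining elements of $F$ are treated by truncated polynomial approximation. The last assertion follows from the asymptotic freeness of Haar unitaries from constant matrices.
\end{proof}

\begin{lemma}\label{null}
Every self-adjoint contraction $x\in M^{(\nu)}$ is a $\|\cdot\|_2$-limit of null self-adjoint contractions in $M^{(\nu)}$.
\end{lemma}

\begin{proof}
For $\mu\geq\nu$ let $z_\mu$ be a pair of self-adjoint contractions generating $M^{(\mu)}$. This factor is also generated by $z_{\mu+1}$ and $\cR_{\mu+1}\cap M^{(\mu)}$. Truncating polynomials to $[-1,1]$, we find formulas $\Theta_\mu$ which take pairs of self-adjoint contractions in $M^{(\mu+1)}$ to such pairs in $M^{(\mu)}$, with $\|\Theta_\mu(z_{\mu+1})-z_\mu\|_2$ as small as we like. In the same way there is a formula $\Theta$ with $\|\Theta(z_\nu)-x\|_2<\delta$.

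Choose $\Theta,\Theta_\nu,\Theta_{\nu+1},\dots$ in this order. Make the error of $\Theta_\mu$ less than $2^{-\mu}\delta/\Lambda_\mu$, where $\Lambda_\mu\geq1$ bounds the Lipschitz constants of all compositions of consecutive earlier formulas. Then the limits
\[ z_\mu'=\lim_{\lambda\to\infty}\Theta_\mu\circ\dots\circ\Theta_\lambda(z_{\lambda+1}) \]
exist and are pairs of self-adjoint contractions in $M^{(\mu)}$. They satisfy $z'_\mu=\Theta_\mu(z'_{\mu+1})$, and $x'=\Theta(z'_\nu)$ is within $3\delta$ of $x$. In good models $\pi(z'_\mu)$ is close to a real subspace of dimension $2\cdot4^{-\mu}k^2$. As $x'$ is a formula in $z'_\mu$, it follows that $\limsup_{\epsilon\to0}\KR_\epsilon(x')/|\log\epsilon|\leq2\cdot4^{-\mu}$. This holds for every $\mu$.
\end{proof}

\section{The Lemma}

\begin{definition}
Fix positive integers $B,h$ and $\ell\geq8$, and put $J=Bh$, $\theta=1/\log\ell$, $\sigma=\theta^2/4$. Given unitaries $v=(v_{j,r})$, $0\leq j<J$, $1\leq r\leq\ell$, and a unitary $u$, define
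\[ u^{(0)}=u,\qquad u^{(j+1)}=v_{j,1}u^{(j)}v_{j,2}u^{(j)}\cdots v_{j,\ell}u^{(j)}, \]
\[ \Phi(u)=\big(\re u^{(0)},\re u^{(h)},\dots,\re u^{((B-1)h)}\big). \]
Let $w_{j,r}$ be the initial segment of the product for $u^{(j+1)}$ which ends with $v_{j,r}$, and let $T_j(X)=\sum_r w_{j,r}Xw_{j,r}^*$. When all these unitaries lie in $\cU(q)$, call $u$ \emph{regular} for $v$ if for each $j<J$ the following hold on $M_q(\mathbb C)$: at most $\theta q^2$ singular values of $T_j$ lie outside $[\sigma\sqrt\ell,3\sqrt\ell]$, and at most $\theta q^2$ singular values of $[\,\cdot\,,\re u^{(j)}]$ are smaller than $\sigma$.
\end{definition}

Each step stretches most directions by about $\sqrt\ell$. The next lemma says that $\Phi(u)$ carries the resulting entropy $\frac12J\log\ell$, that all of it is visible at the scale $\ell^{-h/2-2}$, and that at finer scales the entropy grows only as fast as that of a single unitary.

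\begin{lemma}\label{digit}
There is an absolute constant $C_0$ such that the following hold whenever $\log\ell\geq C_0J^4$, for all $q$ and all $v\in\cU(q)^{J\ell}$.

(i) There are $m$ and $\gamma>0$, depending only on $J$ and $\ell$, such that $u$ is regular if the $*$-moments of $(u,v)$ of order at most $m$ are within $\gamma$ of those of a free family of Haar unitaries.

(ii) For every $\alpha\geq1$ the regular unitaries can be partitioned into at most $\ell^{(J/2+\alpha+1)q^2}$ sets, on each of which every coordinate of $\Phi$ has operator norm diameter at most $\ell^{-\alpha}$.

(iii) A Borel set of regular unitaries on which $\Phi$ has $\|\cdot\|_2$-diameter at most $\ell^{-h/2-2}$ has Haar measure at most $\ell^{-Jq^2/2}$.
\end{lemma}

\begin{proof}
(i) The normalized trace of the operator $X\mapsto wXw^*$ on $M_q(\mathbb C)$ is $|tr_q(w)|^2$. Hence the moments of $T_j^*T_j$ are polynomials in the $*$-moments of $(u,v)$, and the same is true for the commutators. Suppose $(u,v)$ is a free Haar family. Then $w_{j,1},\dots,w_{j,\ell}$ are free Haar unitaries, being obtained from $v_{j,1},\dots,v_{j,\ell}$ by a triangular substitution, and the resulting singular value distribution is that of $|\sum_rw_{j,r}|$. This is the Kesten--McKay law (\cite{HL}), with density
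\[ \frac{\ell\sqrt{4(\ell-1)-x^2}}{\pi(\ell^2-x^2)}\leq\frac2{\sqrt\ell},\qquad 0\leq x\leq2\sqrt{\ell-1}. \]
It gives $[0,\sigma\sqrt\ell]\cup[3\sqrt\ell,\infty)$ mass at most $2\sigma<\theta$. Moreover $u^{(j)}$ is a Haar unitary, so $\re u^{(j)}$ has the arcsine law, under which an interval of length $2\sigma$ has mass at most $\sqrt\sigma<\theta$. All the distributions involved have supports bounded independently of $q$. So the two strict inequalities persist when finitely many moments are perturbed slightly.

For the rest, say that a set $\Omega$ of regular unitaries \emph{determines $u^{(j)}$ to order $\alpha$} if $\|\tilde u^{(j)}-u^{(j)}\|\leq\ell^{-\alpha}$ for all $u,\tilde u\in\Omega$. A \emph{split} is a partition into at most $\exp(C(\log\log\ell+J)q^2)$ pieces. We claim the following, for $j<J$.
\begin{itemize}
\item[(a)] If $\alpha\geq1$ and $\Omega$ determines $u^{(j)}$ to order $\alpha+\frac12$, then after a split each piece determines $u^{(j+1)}$ to order $\alpha$.
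\item[(b)] If $\alpha\geq2$ and $\Omega$ determines both $u^{(j)}$ and $u^{(j+1)}$ to order $\alpha$, then after a split each piece determines $u^{(j)}$ to order $\alpha+\frac12$.
\item[(c)] If $0\leq\alpha\leq3J$ and $\re u^{(j)}$ has $\|\cdot\|_2$-diameter at most $\ell^{-\alpha}$ on $\Omega$, then after a split each piece determines $u^{(j)}$ to order $\alpha$.
\end{itemize}

Fix $u\in\Omega$, and form $w_{j,r}$ and $T_j$ from it. For $\tilde u\in\Omega$ put
\[ X=\tilde u^{(j)}(u^{(j)})^*-1,\qquad Y=\tilde u^{(j+1)}(u^{(j+1)})^*-1. \]
Then $1+Y=\prod_{r=1}^\ell(1+w_{j,r}Xw_{j,r}^*)$ is a product of unitaries. Consequently $\|Y\|\leq\ell\|X\|$, and
\[ \|Y-T_jX\|\leq\ell^2\|X\|^2\qquad\text{if }\ell\|X\|\leq1. \]

In case (a) we have $\|Y\|\leq\ell^{1/2-\alpha}$ and $\|Y-T_jX\|\leq\ell^{-\alpha}$. Let $L$ be the image under $T_j$ of the span of the singular vectors with singular value above $3\sqrt\ell$. Then $\operatorname{dist}_2(Y,L)\leq4\ell^{-\alpha}$. Apply Lemma \ref{linear} to $Y$, with $\epsilon=\ell^{-\alpha}$, $r=\sqrt\ell\,\epsilon$ and $\lambda=4$.

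In case (b) we have $\|T_jX\|_2\leq\ell^{-\alpha}+\ell^{2-2\alpha}\leq2\ell^{-\alpha}$. So $X$ is within $2\sigma^{-1}\ell^{-\alpha-1/2}$ of the span of the singular vectors with singular value below $\sigma\sqrt\ell$. Apply Lemma \ref{linear} to $X$, with $\epsilon=\ell^{-\alpha-1/2}$, $r=\sqrt\ell\,\epsilon$ and $\lambda=2/\sigma$.

In case (c), $\tilde u^{(j)}$ commutes with its own real part, so $\|[\tilde u^{(j)},\re u^{(j)}]\|_2\leq2\ell^{-\alpha}$. Apply Lemma \ref{linear} to $\tilde u^{(j)}$, with $\epsilon=\ell^{-\alpha}$, $r=1$ and $\lambda=2/\sigma$.

In all three cases the number of pieces is at most $(C/\sigma)^{2q^2}(3\ell^{3J})^{2\theta q^2}$. Since $\ell^\theta=e$, this proves the claim. If $C_0$ is large, then $3J^2$ successive splits produce at most $\ell^{q^2/2}$ pieces.

(ii) Partition the regular unitaries into $(C\ell^{\alpha+J/2})^{q^2}$ sets which determine $u^{(0)}$ to order $\alpha+J/2$, and apply (a) $J$ times. Each resulting piece determines all the $u^{(j)}$ to order $\alpha$.

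(iii) By $B$ applications of (c) we may determine $u^{(0)},u^{(h)},\dots,u^{((B-1)h)}$ to order $h/2+2$. By $J$ applications of (a) we may then determine all of $u^{(0)},\dots,u^{(J)}$ to order $2$. Now work backwards. Once $u^{(j+1)}$ is determined to order $2+(J-j-1)/2$, a further $J-j$ applications of (b) determine $u^{(j)}$ to order $2+(J-j)/2$. After at most $3J^2$ splits in all, each piece determines $u^{(0)}$ to order $2+J/2$. The Haar measure of the set is therefore at most $\ell^{q^2/2}(C\ell^{-2-J/2})^{q^2}\leq\ell^{-Jq^2/2}$.
\end{proof}

\section{The Theorem}

\begin{definition}
A function $f:[0,\infty)\to\mathbb R$ is \emph{$n$-admissible} if
\[ s-t\leq f(s)-f(t)\leq n(s-t)\qquad (s\geq t). \]
A self-adjoint $n$-tuple $a$ \emph{has profile} $f$ if $f$ is $n$-admissible and the following hold.
\begin{itemize}
\item[(A)] $\KK_{e^{-t}}(a)\leq f(t)+o(t)$.
\item[(B)] There are $R$ and a function $\omega(t)=o(t)$ with this property. For all $m,\gamma,T$ and all sufficiently large $k$, the set $\Gamma_R(a;m,k,\gamma)$ carries a conjugation invariant probability measure which gives each ball of radius $e^{-t}$, $t=1,\dots,T$, mass at most $\exp(-k^2(f(t)-\omega(t)))$.
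\end{itemize}
\end{definition}

\begin{lemma}\label{profile}
If $a$ has profile $f$, then $\KK_{e^{-t}}(a)$, $\underline{\KK}_{e^{-t}}(a)$ and $\mathbb P_{e^{-t}}(a)$ all equal $f(t)+o(t)$, and
\[ \delta_0(a)=\limsup_{t\to\infty}\frac{f(t)}t,\qquad\mathbb H(a)=\liminf_{t\to\infty}\frac{f(t)}t. \]
If $b$ is free from $a$ and has profile $g$, then $(a,b)$ has profile $f+g$.
\end{lemma}

\begin{proof}
Condition (B) bounds $\underline{\KK}_{e^{-t}}(a)$ from below. With (A) this gives the first assertion, and Jung's formula gives $\delta_0$. Covering by balls of equal radius shows that $\mathbb H(a)\leq\liminf f(t)/t$.

For the reverse inequality let $0<r<r'<\liminf f(t)/t$, and fix $m,\gamma$. Take $T$ so large that perturbing each entry by at most $e^{-T}$ in operator norm maps $\Gamma_R(a;m,k,\gamma/2)$ into $\Gamma_{R+1}(a;m,k,\gamma)$. Convolve the measure given by (B) on the former set with the uniform measure on these perturbations. Let $E$ be a set of diameter $\rho\leq\epsilon$, where $\epsilon$ is small in terms of $r$ and $r'$. If $\rho\geq e^{-T}$, then $E$ has mass at most $\rho^{rk^2}$ directly by (B). If $\rho<e^{-T}$, then (B) and comparison of volumes bound its mass by
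\[ \exp(-k^2(r'T-O(1)))\,(\rho e^T)^{nk^2}, \]
which is at most $\rho^{rk^2}$ for large $T$, since $r\leq n$. Hence $H_\epsilon^{rk^2}(\Gamma_{R+1}(a;m,k,\gamma))\geq1$ for large $k$, and $\mathbb H(a)\geq r$.

Finally, $\KK_{2\epsilon}(a,b)\leq\KK_\epsilon(a)+\KK_\epsilon(b)$ gives (A) for $(a,b)$. To get (B), restrict the product of the two measures to the joint microstates and renormalize, using \eqref{af}.
\end{proof}

\begin{theorem}\label{main}
Let $n\geq2$ and $M=P*L(\mathbb F_\infty)$ with $P$ embeddable, for instance $M=L(\mathbb F_2)$. Every $n$-admissible function is the profile of a self-adjoint $n$-tuple which generates $M$.

Conversely, if a self-adjoint $n$-tuple $a$ generates a diffuse embeddable algebra, then $\mathbb P_{e^{-t}}(a)=f(t)+o(t)$ for some $n$-admissible $f$.
\end{theorem}

\begin{proof}
Let $f$ be $n$-admissible. The tuple will consist of $d$ and of a series of digits added to a null element $y$. The purpose of $y$ is to make the tuple generate $M$.

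\vspace{.1in}

\noindent\emph{The element $y$.} Let $x_1,x_2,\dots$ be $\|\cdot\|_2$-dense in the unit ball of $M$. For $j\geq2$ use Lemma \ref{null} to choose null self-adjoint contractions $z_{j,2},z_{j,3}\in M^{(j)}$, so close to a generating pair that $x_1,\dots,x_j$ are at distance less than $1/j$ from $W^*(\cR_j,z_{j,2},z_{j,3})$. Put $z_{j,\beta}=0$ for $\beta\geq4$, and
\[ y_j=4^{-j}\sum_{\beta=2}^{2^j-1}(2+z_{j,\beta})e^{(j)}_{1\beta},\qquad y=\sum_{j\geq2}(y_j+y_j^*). \]
The series converges in norm. Since $e^{(j)}_{11}=p_{j-1}-p_j$, we have
\begin{equation}\label{read} e^{(j)}_{11}\,y\,(1-p_{j-1})=y_j. \end{equation}
The partial sums are null. The tail after the $j$th term vanishes when compressed by $1-p_j$, so in good models it is close to a real subspace of dimension at most $2^{1-j}k^2$. Hence $y$ is null.

The polar decompositions of the elements $y_je^{(j)}_{\beta\beta}$ show that $W^*(d,y_j)$ contains $e^{(j)}_{1\beta}$ and $z_{j,\beta}e^{(j)}_{\beta\beta}$ for all $\beta\geq2$. It therefore contains the compression of $W^*(\cR_j,z_{j,2},z_{j,3})$ by $1-p_j$. Thus $x_1,\dots,x_j$ can be approximated with error less than $1/j+2^{1-j/2}$ by $*$-polynomials in $y_j$ with coefficients in $W^*(d)$. By continuity there is $\eta_j>0$ such that
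\begin{equation}\label{robust}
\operatorname{dist}_2(x_r,W^*(d,y'))<1/j+2^{1-j/2}\qquad(r\leq j,\ \|y'-y_j\|\leq\eta_j).
\end{equation}

\vspace{.1in}

\noindent\emph{The digits.} Put $t_i=e^{\sqrt i}$ and $L_i=t_{i+1}-t_i$, so that $L_i\sim t_i/(2\sqrt i)$. Choose integers $0\leq\mu_i\leq\nu_i$ tending to infinity so slowly that
\begin{equation}\label{slow} \sum_{i:\,\mu_i\geq j}e^{-t_i}\leq\eta_j\qquad(j\geq2). \end{equation}
Let $s_i=(f(t_{i+1})-f(t_i))/L_i-1$, which lies in $[0,n-1]$, and define
\[ B_i=\lfloor s_i(1-2^{-\mu_i})^2N_i^2\rfloor,\qquad h_i=i,\qquad J_i=iB_i, \]
\[ \ell_i=\Big\lfloor\exp\frac{L_i}{i/2+3}\Big\rfloor,\qquad \kappa_i=\frac{J_i\log\ell_i}{2N_i^2}. \]
Then $J_i=O(i^3)$, whereas $\log\ell_i$ grows faster than any power of $i$. We discard finitely many indices, so that for all remaining ones
\[ \log\ell_i\geq C_0J_i^4,\qquad \ell_i\geq20B_iN_i,\qquad 1\leq L_i\leq t_i,\qquad\textstyle\sum_ie^{-t_i}\leq1. \]
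Note that $\sum_{j\geq i}e^{-t_j}\leq2e^{-t_i}$. Since $\kappa_i=(s_i+o(1))L_i$ and $L_i=o(t_i)$,
\begin{equation}\label{total} \sum_{t_i<t}\kappa_i=f(t)-t+o(t). \end{equation}

If $B_i=0$, let $\Psi_i=0$ and $u_i'=1$; all estimates below are then trivial for this index. Otherwise apply Section 2 with $B_i,h_i,\ell_i$, and let $(m,\gamma)$ be given by Lemma \ref{digit}(i). Choose the unitaries $v$ in $M^{(\nu_i)}\cap\bigcup_\nu\cR_\nu$, with $*$-moments so close to those of a free Haar family that the $*$-moments of $(u_i,v)$ of order at most $m$ are within $\gamma/3$ of those of a free Haar family. This is possible because $u_i$ is a Haar unitary free from $v$. Let $\Phi_i$ be the resulting map.

The self-adjoint $(n-1)$-tuples in $(1-p_{\mu_i})\cR_{\nu_i}(1-p_{\mu_i})$ form a real space of dimension at least $B_i$. Choose orthonormal tuples $E_{i,1},\dots,E_{i,B_i}$ in it. For a unitary $u$ commuting with $\cR_{\nu_i}$ put
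\[ \Psi_i(u)=\frac1{B_iN_i}\sum_{\beta=1}^{B_i}E_{i,\beta}\otimes\Phi_i(u)_\beta. \]
This is a formula in $u$, and we use the same symbol for its evaluation at matrices $U\in\cU(k/N_i)$. The entries of $\Psi_i(u)$ are self-adjoint contractions, $\|\Psi_i(u)\|_2\leq1$, and
\[ \|\Psi_i(u)-\Psi_i(\tilde u)\|_2=(B_iN_i)^{-1}\|\Phi_i(u)-\Phi_i(\tilde u)\|_2. \]
We have $20B_iN_ie^{-L_i}\leq\ell_i^{-i/2-2}$. So Lemma \ref{digit}(iii), with $q=k/N_i$, shows that for every ball $\mathcal B$ of radius $10e^{-L_i}$,
\begin{equation}\label{small}
\operatorname{Haar}\{U\in\cU(k/N_i):U\text{ regular},\ \Psi_i(U)\in\mathcal B\}\leq e^{-\kappa_ik^2}.
\end{equation}

Apply Lemma \ref{null} to a multiple of $\arg u_i$ and exponentiate. This gives a null unitary $u_i'\in M^{(\nu_i)}$, which we take so close to $u_i$ that the moment condition holds for $(u_i',v)$ with $2\gamma/3$, and that
\begin{equation}\label{close} \|\Psi_i(u_i')-\Psi_i(u_i)\|_2\leq e^{-t_i^2}. \end{equation}
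The tuple $D_i=\Psi_i(u_i')$ is null. In good models $\pi(D_i)$ is as close as we please to $\Psi_i(U)$ for some regular $U\in\cU(k/N_i)$. Hence Lemma \ref{digit}(ii), with $\alpha=1+|\log\epsilon|/\log\ell_i$, gives
\begin{equation}\label{large}
\KR_\epsilon(D_i)\leq\kappa_i+N_i^{-2}(2\log\ell_i+|\log\epsilon|)\qquad(0<\epsilon\leq1).
\end{equation}

Identify $y$ with the $(n-1)$-tuple $(y,0,\dots,0)$, and define
\[ \tilde a=y+\sum_ie^{-t_i}D_i,\qquad a=(d,\tilde a). \]
If $\mu_i<j$, then $e^{(j)}_{11}D_i=0$. By \eqref{read} and \eqref{slow} the element $e^{(j)}_{11}a_2(1-p_{j-1})$ of $W^*(a)$ is therefore within $\eta_j$ of $y_j$ in norm. By \eqref{robust}, $a$ generates $M$.

\vspace{.1in}

\noindent\emph{Condition} (A). Put
\[ \omega_0(t)=\KR_{e^{-2t}}(y)+\sum_i\min\{\KR_{e^{-2t}}(D_i),\,4tN_i^{-2}\}. \]
Since $y$ and the $D_i$ are null and $\sum_iN_i^{-2}<\infty$, dominated convergence gives $\omega_0(t)=o(t)$. If $t_i<t$, then $\log\ell_i\leq t$, and \eqref{large} gives $\KR_{e^{-2t}}(D_i)\leq\kappa_i+4tN_i^{-2}$. So by \eqref{sum}, for $t\geq1$ and every set $S$ of indices with $t_i<t$,
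\begin{equation}\label{partial}
\KR_{e^{-t}}\Big(y+\sum_{i\in S}e^{-t_i}D_i\Big)\leq\sum_{i\in S}\kappa_i+\omega_0(t).
\end{equation}
The terms with $t_i\geq t$ contribute at most $2e^{-t}$ to $\tilde a$, and $\KR_\epsilon(d)=0$. Together with \eqref{total} this yields $\KR_{5e^{-t}}(a)\leq f(t)-t+o(t)$. Lemma \ref{models}(i) now gives (A).

\vspace{.1in}

\noindent\emph{Condition} (B). It suffices to treat large integers $t$, since $\omega$ may be enlarged at the others. Put
\[ S_t=\{i:t_i\geq\sqrt t,\ t_{i+1}\leq t\},\qquad y(t)=y+\sum_{t_i<\sqrt t}e^{-t_i}D_i, \]
and let $\rho_t=e^{-t_j}$, where $t_j$ is the last of the times $t_i$ not exceeding $t$. Thus $e^{-t}\leq\rho_t\leq e^{-t_{i+1}}$ for $i\in S_t$. By \eqref{close},
\[ \Big\|\tilde a-y(t)-\sum_{i\in S_t}e^{-t_i}\Psi_i(u_i)\Big\|_2\leq3\rho_t. \]
By \eqref{total} and \eqref{partial},
\begin{equation}\label{two}
\sum_{i\in S_t}\kappa_i=f(t)-t+o(t),\qquad \KR_{e^{-t}}(y(t))=o(t).
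\end{equation}

Fix $R>\max_j\|a_j\|$ and $m,\gamma,T$. For a test to be specified, let $k'=2^\nu\lfloor k/2^\nu\rfloor$, and let $\pi=\pi_{k'}$ be the random map of Lemma \ref{models}(ii). Let $\mathcal G$ be the event that $\pi$ is a model. We choose the test so that, for large $k$ and all $t\leq T$ under consideration, the following hold on $\mathcal G$:
\begin{itemize}
\item $\pi(a)\oplus0\in\Gamma_R(a;m,k,\gamma)$ and $\|\pi(d)\oplus0-d_k\|_2\leq e^{-T}$;
\item $U_i$ is regular for each $i\in S_t$ with $B_i>0$;
\item $\|\pi(\tilde a)-\pi(y(t))-\sum_{i\in S_t}e^{-t_i}\Psi_i(U_i)\|_2\leq4\rho_t$;
\item $\pi(y(t))$ lies in one of at most $\exp(k^2(\KR_{e^{-t}}(y(t))+1))$ nonrandom balls of radius $e^{-t}$.
\end{itemize}
Let $V\in\cU(k)$ be Haar distributed and independent of $\pi$, and put $\xi=V(\pi(a)\oplus0)V^*$. Suppose that $\mathcal G$ occurs and $\xi$ lies in a given ball of radius $e^{-t}$.

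First, $Vd_kV^*$ then lies in a given ball of radius $2e^{-t}$. If $V$ and $V'$ both have this property, then $\|[V^*V',d_k]\|_2\leq4e^{-t}$. Apply \eqref{orbit} with $\theta=1/t$, $\sigma=1/(4t)$ and $r=2$. For large $k$ this shows that the condition on $V$ has probability at most $\exp(-k^2(t-C\log t))$.

Next fix $V$, and fix one of the balls available for $\pi(y(t))$. Then $\pi(\tilde a)$ lies in a given ball of radius $2e^{-t}$, and so $\sum_{i\in S_t}e^{-t_i}\Psi_i(U_i)$ lies in a given ball of radius $7\rho_t$. For $i\in S_t$ the terms with index larger than $i$ have total norm at most $2e^{-t_{i+1}}$. Hence $\Psi_i(U_i)$ lies in a ball of radius $9e^{-L_i}$ whose center depends only on the $U_j$ with $j<i$. The $U_i$ are independent, so successive conditioning and \eqref{small} bound the probability of this by $\exp(-k'^2\sum_{i\in S_t}\kappa_i)$.

Sum over the balls for $\pi(y(t))$. For large $k$, the probability that $\mathcal G$ occurs and $\xi$ lies in the given ball is at most
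\[ \exp\Big(-k^2\Big(t+\sum_{i\in S_t}\kappa_i-\KR_{e^{-t}}(y(t))-C\log t\Big)\Big). \]
The probability of $\mathcal G$ tends to $1$. By \eqref{two}, the law of $\xi$ conditioned on $\mathcal G$ satisfies (B), with a function $\omega$ independent of $m,\gamma,T$. Thus $a$ has profile $f$.

\vspace{.1in}

\noindent\emph{The converse.} Now let $a$ be any self-adjoint $n$-tuple generating a diffuse embeddable algebra. Fix a cutoff $R>\max_j\|a_j\|$, and let $\phi(t)$ be the covering entropy at scale $e^{-t}$ with this cutoff. Covering balls by smaller balls gives
\begin{equation}\label{up} \phi(s)\leq\phi(t)+n(s-t)+n\log3\qquad(s\geq t). \end{equation}

Let $\theta>0$. Approximate a self-adjoint element with nonatomic distribution by a self-adjoint polynomial $p(a)$. We can arrange that for some $\sigma>0$ and all sufficiently precise microstates $\xi$, at most $\theta k^2$ singular values of $[\,\cdot\,,p(\xi)]$ are smaller than $\sigma$. Let $\epsilon\leq\rho\leq1$ and $\mathcal V=\{V\in\cU(k):\|V-1\|\leq\rho\}$. The polynomial $p$ is Lipschitz on $R$-bounded tuples. So by \eqref{orbit}, the set of $V\in\mathcal V$ for which $V\xi V^*$ lies in a given $\epsilon$-ball has Haar measure at most
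\begin{equation}\label{local} C_\theta^{k^2}(\rho/\epsilon)^{2\theta k^2}\epsilon^{k^2}, \end{equation}
where $C_\theta$ depends only on $a,R,\theta$. As $\mathcal V$ has measure at least $(\rho/C)^{k^2}$, at least $(CC_\theta)^{-k^2}(\rho/\epsilon)^{(1-2\theta)k^2}$ balls of radius $\epsilon$ are needed to cover $\{V\xi V^*:V\in\mathcal V\}$. This set lies within $2\sqrt nR\rho$ of $\xi$. Let $\xi$ run over a maximal $(4\sqrt nR+3)\rho$-separated set of microstates; then no $\epsilon$-ball meets two of these sets. Using \eqref{up} to absorb the constant factor in the radius, we get $\phi(s)\geq\phi(t)+(1-2\theta)(s-t)-C_\theta'$ for $s\geq t$. Since $\theta$ is arbitrary,
\begin{equation}\label{down} \phi(s)\geq\phi(t)+(s-t)-\omega_1(s),\qquad\omega_1(s)=o(s). \end{equation}

Define
\[ \psi(t)=\sup_{0\leq u\leq t}(\phi(u)+t-u),\qquad f(t)=\inf_{0\leq u\leq t}(\psi(u)+n(t-u)). \]
By \eqref{down}, $\phi\leq\psi\leq\phi+\omega_1$. The function $\psi(t)-t$ is nondecreasing, and $\psi$ inherits \eqref{up}, so $\psi-n\log3\leq f\leq\psi$. Finally $f(t)-nt$ is nonincreasing by definition, and $f(t)-t$ is nondecreasing because $\psi(t)-t$ is. Thus $f$ is $n$-admissible and $\phi=f+o(t)$.
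\end{proof}

In the two corollaries we use piecewise linear functions with a constant slope on each interval $[j!,(j+1)!]$. For such a function, $f(t)/t$ is asymptotically a weighted average of the slopes, and at $t=(j+1)!$ it differs from the $j$th slope by $o(1)$. Letting the slope alternate between $\alpha$ and $\beta$, we get:

\begin{corollary}
Let $n\geq2$ and $1\leq\alpha\leq\beta\leq n$. There is a self-adjoint $n$-tuple $a$ generating $L(\mathbb F_2)$ with
\[ \mathbb H(a)=\liminf_{\epsilon\to0}\frac{\mathbb P_\epsilon(a)}{|\log\epsilon|}=\alpha,\qquad\delta_0(a)=\beta. \]
\end{corollary}

\begin{remark}
The inequalities in the proof of Lemma 2.2 of \cite{J1} show that $\chi(a+\epsilon s:s)=\mathbb P_\epsilon(a)+n\log\epsilon+O(1)$ for a semicircular family $s$ free from $a$. So the theorem also describes the quantity in Voiculescu's original definition of $\delta_0$, and the upper limit there need not be a limit.
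\end{remark}

\begin{corollary}
If $a$ and $b$ are freely independent self-adjoint tuples, each generating a diffuse embeddable algebra, then
\[ \max\{\delta_0(a),\delta_0(b)\}+1\leq\delta_0(a,b)\leq\delta_0(a)+\delta_0(b). \]
These bounds cannot be improved. Given $n\geq2$, $\alpha,\beta\in[1,n]$ and $\max\{\alpha,\beta\}+1\leq\lambda\leq\alpha+\beta$, there are freely independent $n$-tuples $a$ and $b$, each generating a copy of $L(\mathbb F_2)$, with
\[ \delta_0(a)=\alpha,\qquad\delta_0(b)=\beta,\qquad\delta_0(a,b)=\lambda. \]
\end{corollary}

\begin{proof}
The upper bound is subadditivity. For the lower bound let $\mu$ be the uniform measure on a maximal $3\epsilon$-separated set of microstates for $a$, and let $\mu'$ be the law of $V\xi V^*$, where $\xi$ is one precise microstate for $b$ and $V$ is Haar distributed. The argument for \eqref{local}, with $r=2$ in \eqref{orbit}, shows that $\mu'$ gives $\epsilon$-balls mass at most $C_\theta^{k^2}\epsilon^{(1-2\theta)k^2}$. By \eqref{af} we get $\delta_0(a,b)\geq\delta_0(a)+1-2\theta$ for every $\theta>0$. The roles of $a$ and $b$ can be exchanged.

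For the examples write $\lambda=\alpha'+\beta'$ with $1\leq\alpha'\leq\alpha$ and $1\leq\beta'\leq\beta$. Let the slopes of $(f,g)$ cycle through $(\alpha,1)$, $(1,\beta)$ and $(\alpha',\beta')$. The upper limits of $f(t)/t$, $g(t)/t$ and $(f(t)+g(t))/t$ are then $\alpha$, $\beta$ and $\lambda$. Take tuples with profiles $f$ and $g$ in the two factors of $L(\mathbb F_2)*L(\mathbb F_2)$, and apply Lemma \ref{profile}.
\end{proof}

When the slopes alternate between $(n,1)$ and $(1,n)$, both tuples have $\delta_0=n$ and $\mathbb H=1$, while their union has $\delta_0=\mathbb H=n+1$. The case $n=2$ is the example of the introduction. It shows that the free Hausdorff dimension is not even subadditive.

\vspace{.1in}

Jung's formula contains two upper limits, one in $\epsilon$ and one in the matrix size $k$. We have shown that the first is essential. We do not settle whether the second is; that question belongs to the large deviation problem for several GUE matrices (see \cite{Je}). In our examples $\KK_\epsilon$ and $\underline{\KK}_\epsilon$ agree up to $o(|\log\epsilon|)$. The failure of additivity therefore does not come from the limit in $k$, and it cannot be repaired by taking that limit along an ultrafilter.

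\end{document}
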